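\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\vb}{v_{\mathbf b}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[BGK equation under gravity]{BGK model under gravity in a bounded domain:\\
large data, heated walls and a finite-dimensional attractor}
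\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:} We consider the nonlinear BGK equation in a bounded $C^1$ domain of $\R^3$ with diffuse reflection, under a uniform gravitational field of any positive strength. The collision frequency is constant or, more generally, bounded. No smallness is assumed on the initial data, the Knudsen number, the variation of the wall temperature or the sliding velocity of the wall. We prove that every solution is eventually confined between two Maxwellians that depend on the data only through the mass, and that the dynamics has a compact global attractor of finite dimension in a weighted $L^\infty$ space. When the wall is nearly isothermal and nearly at rest, the attractor is a single steady state, and all solutions converge to it exponentially. The main step is a uniform-in-time $L^\infty$ estimate. It rests on the fact that a cold concentration of gas falls freely until it meets the wall, whereas a warm one disperses.

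\section{Introduction}

The BGK equation \cite{BGK} replaces the Boltzmann collision integral by a relaxation towards the local Maxwellian. It retains the conservation laws and the $H$-theorem, and it is a standard tool for computing rarefied flows. Many such flows take place in a closed vessel whose walls are unevenly heated or slide along themselves. The gas is then kept out of equilibrium forever and may develop patterns, as in the computations of B\'enard convection in \cite{SAS}. Two basic questions are whether every solution stays bounded, and how many degrees of freedom survive as $t\to\infty$.

We answer these questions for the equation
\begin{equation}\label{bgk}
\p_tF+v\cdot\nabla_xF-g\,\p_{v_3}F=\nu\,(M(F)-F),\qquad F|_{t=0}=F_0,
\end{equation}
where $g>0$ is the acceleration of gravity, $v\in\R^3$, and $x$ lies in a bounded connected open set $\Omega\subset\R^3$ with $C^1$ boundary. We choose the origin and $H>0$ so that $0<x_3<H$ in $\Omega$. The local Maxwellian is
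\[
M(F)=\frac{\rho}{(2\pi T)^{3/2}}\,e^{-\frac{|v-U|^2}{2T}},\qquad
(\rho,\ \rho U,\ 3\rho T)=\int_{\R^3}(1,\ v,\ |v-U|^2)F\dd v .
\]
The collision frequency $\nu=\nu(\rho,T)$ is locally Lipschitz on $(0,\infty)^2$ and satisfies
\begin{equation}\label{nu}
0<\nu\le\bar\nu
\end{equation}
for some constant $\bar\nu$. The main example is the classical model with an arbitrary constant $\nu$. Where $\rho=0$ we set $M(F)=0$ and $\nu=\bar\nu$.

For constant $\nu$, Perthame \cite{P} constructed global weak solutions. Perthame and Pulvirenti \cite{PP} obtained uniqueness on the torus by means of weighted $L^\infty$ bounds, which grow exponentially in time. Desvillettes \cite{D} studied the approach to Maxwellians by compactness, without a rate. The available rates require either smallness or an unproved uniform bound. Yun \cite{Y} treated small perturbations of a Maxwellian, and Bae, Ko, Lee and Yun \cite{BKLY} allowed large amplitudes with small relative entropy; see \cite{DW} for the Boltzmann equation. Recently Lee \cite{L} proved exponential relaxation of large solutions on $\mathbb T^3$ under the hypothesis that the density stays bounded for all time. That result is conditional, like the Desvillettes--Villani theorem \cite{DV}.

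Our starting point is the work of Chen, Klingenberg and Pirner \cite{CKP}. They consider a smooth bounded domain with an isothermal diffuse wall, $g=0$ and $\nu=\rho^\eta T^\omega$. Using Guo's $L^2$--$L^\infty$ method \cite{G}, they prove global well-posedness and exponential decay for small perturbations of the wall Maxwellian. For large data, Choi and Song \cite{CS} constructed renormalized solutions with $\nu=\rho$ in a slab.

With a non-isothermal wall there is a further difficulty: the entropy is no longer monotone. Steady BGK solutions with large boundary data are known in a slab \cite{U}. For the Boltzmann equation in three-dimensional domains, the stability theory of \cite{EGKM,Me} concerns small temperature variations and data close to the steady state, and \cite{AEMN} treats B\'enard rolls near their onset. In fluid mechanics, the two-dimensional B\'enard problem has a finite-dimensional attractor \cite{FMT}, and three-dimensional compressible convection has a trajectory attractor of weak solutions \cite{FS}. We know of no earlier finite-dimensional attractor for a nonlinear Boltzmann or BGK equation in three space dimensions with large boundary forcing.

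Let $n(x)$ be the outward unit normal, and put
\[
\gamma_\pm=\{(x,v)\in\p\Omega\times\R^3:\ \pm n(x)\cdot v>0\}.
\]
The wall has temperature $T_w$ and velocity $U_w$. These are Borel functions on $\p\Omega$ such that, for some $A\ge1$,
\begin{equation}\label{wall}
A^{-1}\le T_w\le A,\qquad |U_w|\le A,\qquad U_w\cdot n=0 .
\end{equation}
Diffuse reflection means that
\begin{equation}\label{bc}
F|_{\gamma_-}=\mu_w\,j_F,\qquad
j_F(t,x)=\int_{n\cdot v>0}F\,(n\cdot v)\dd v,\qquad
\mu_w(x,v)=\frac{1}{2\pi T_w^2}\,e^{-\frac{|v-U_w|^2}{2T_w}} .
\end{equation}
Since $\int_{n\cdot v<0}\mu_w|n\cdot v|\dd v=1$, the mass $m=\iint F\dd x\dd v$ is conserved. We always assume $m>0$.

Fix $q>5$, and put $\cD=(\Omega\times\R^3)\cup\gamma_+$. Let $\cX$ be the Banach space of Borel functions on $\cD$ with finite norm
\[
\|f\|=\sup_{\cD}\,w|f|,\qquad w(x,v)=(1+|v|^2+2gx_3)^{q/2}.
\]
We use functions defined everywhere in order to avoid null sets. A \emph{solution} is a nonnegative Borel function $F$, with $\|F(t)\|$ locally bounded in $t\ge0$, that satisfies \eqref{bgk} and \eqref{bc} along characteristics (Definition \ref{def:sol}). We call $F_0$ \emph{positive} if $\inf\{F_0(x,v):|v|\le R\}>0$ for every $R$.

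Our main results are the following.

\begin{theorem}\label{thm:bound}
Assume $g>0$, \eqref{nu} and \eqref{wall}. For every positive $F_0\in\cX$ there is a unique global solution $F(t)=\Phi_tF_0$.

Moreover, there is a constant $C_*$, depending only on $\Omega,g,\bar\nu,q,A$, such that every solution of mass $m$, with positive data or not, satisfies
\begin{equation}\label{main}
\|F(t)\|\le C_*\big(e^{-t}\|F_0\|+m\big)\qquad\text{for all }t\ge0 .
\end{equation}
For $t\ge t_0:=C_*+\log^+(\|F_0\|/m)$ it satisfies
\begin{equation}\label{gauss}
C_*^{-1}m\,e^{-C_*|v|^2}\le F(t,x,v)\le C_*m\,e^{-|v|^2/C_*}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:attr}
Under the same assumptions, for each $m>0$ there is a nonempty compact set $\cA\subset\cX$ of positive functions of mass $m$ with the following properties.
\begin{enumerate}
\item $\Phi_t\cA=\cA$ for all $t\ge0$. Every solution of mass $m$ satisfies $\operatorname{dist}_{\cX}(F(t),\cA)\to0$, uniformly for $F_0$ in bounded subsets of $\cX$.
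\item The upper box-counting dimension of $\cA$ in $\cX$ is finite.
\item There is a finite partition $\Omega_1,\dots,\Omega_N$ of $\Omega$ such that, if two solutions $F,G$ of mass $m$ satisfy
\[
\lim_{t\to\infty}\int_{\Omega_i}\int_{\R^3}(1,v,|v|^2)(F-G)(t)\dd v\dd x=0,\qquad i=1,\dots,N,
\]
then $\|F(t)-G(t)\|\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:conv}
Assume $g>0$ and \eqref{nu}, and let $m>0$. There are $\delta_0,\lambda,C>0$, depending only on $\Omega,g,\nu,q,m$, such that the following holds whenever
\[
\delta_w:=\sup_{\p\Omega}\big(|T_w-1|+|U_w|\big)\le\delta_0 .
\]
There is exactly one steady solution $F_s\in\cX$ of mass $m$, and every solution of mass $m$ satisfies
\[
\|F(t)-F_s\|\le Ce^{-\lambda t}\|F_0\|\qquad\text{for all }t\ge0 .
\]
If $\delta_w=0$, then $F_s$ is the barometric Maxwellian $\mu_g=c_m\,e^{-|v|^2/2-gx_3}$ of mass $m$.
\end{theorem}

\begin{remark}\label{rem:idea}
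The bound of \cite{PP} grows because $\sup_vM(F)$ can exceed $\sup_vF$ by a fixed factor, and this loss can recur at each collision. We split the collisions according to the local temperature.

At a temperature bounded below, a large Maxwellian needs a large density. Particles coming from the wall keep the pressure $\rho T$ above a multiple of $m$. Hence large Maxwellians occupy a small volume, and free flight disperses what they emit (Lemma \ref{lem:avg}).

At low temperature we have no such gain. However, a cold collision hardly changes the velocity, so a chain of cold collisions follows a parabola, and a parabola leaves $\Omega$ in bounded time. We express this through a weight that decreases along parabolas at an arbitrarily large rate, while the loss in a sufficiently cold collision is an absolute constant (Lemmas \ref{lem:cold} and \ref{lem:escape}). The proof of Theorem \ref{thm:bound} does not use the entropy, which is why the wall data may be arbitrary.
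\end{remark}

\begin{remark}
The assumptions $g>0$ and $\nu\le\bar\nu$ are both used in an essential way. Gravity may be as weak as we wish, but our constants degenerate as $g\to0$. We do not settle the three-dimensional large-data problem with $g=0$, where a cold concentration can remain at rest.

Condition \eqref{nu} allows $\min\{\rho^\eta T^\omega,\bar\nu\}$ for any $\eta,\omega,\bar\nu$, but not the untruncated law. If $\eta\ge\omega\ge0$ and $\eta>0$, then $\rho^\eta T^\omega\le C\|F\|^\eta$. In that case \eqref{main} shows that the truncation is never active when $\|F_0\|$ is small enough, although the gas may be far from every Maxwellian.
\end{remark}

Several tools are borrowed. The change of variables from velocity to position in the Duhamel formula is that of \cite{G}, also used in \cite{CKP,DW}. Doeblin conditions for a collisionless gas with diffuse walls appear in \cite{B}, and the mixing effect of gravity on such a gas was studied in \cite{JK}. Escape functions come from scattering theory \cite{MRS}. The passage from a squeezing inequality to finite dimension and determining functionals goes back to Foias--Prodi and Ladyzhenskaya; see \cite{Ch}. The new steps are these:
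\begin{enumerate}
\item \textbf{Uniform bound:} an $L^\infty$ estimate for arbitrary solutions, obtained by separating cold and warm collisions.
\item \textbf{Finite dimension:} a squeezing inequality that controls the difference of two solutions by finitely many hydrodynamic averages.
\item \textbf{Global stability:} exponential convergence for a nearly isothermal wall, with a rate that depends on the data only through the mass.
\end{enumerate}

\textbf{Outline.} Section \ref{sec:pre} treats the characteristics, the collisionless problem, the local Maxwellian and well-posedness. Section \ref{sec:linf} contains the uniform $L^\infty$ estimate and the proof of Theorem \ref{thm:bound}. Theorem \ref{thm:attr} is proved in Section \ref{sec:stab}, and Theorem \ref{thm:conv} in Section \ref{sec:diss}. The Doeblin condition is proved in the appendix.

\section{Preliminaries}\label{sec:pre}

In Sections \ref{sec:pre} and \ref{sec:linf}, the constants $C,c>0$ depend only on $\Omega,g,\bar\nu,q,A$, unless stated otherwise. We write
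\[
\cT=\p_t+v\cdot\nabla_x-g\p_{v_3},\qquad \jv=(1+|v|^2)^{1/2},\qquad
\|f\|_1=\iint_{\Omega\times\R^3}|f|,\qquad a(f)=\int_{\R^3}(1,v,|v|^2)f\dd v .
\]
Source terms are extended by zero to $\gamma_+$. In Gronwall arguments, a supremum norm is replaced by its running supremum in time, so its measurability is not an issue.

\subsection{Characteristics}

For $(x,v)\in\cD$, the backward characteristic and its exit data are
\[
Z(s)=(X(s),V(s))=\big(x-sv-\tfrac g2s^2e_3,\ v+gse_3\big),
\]
\[
\tb=\inf\{s>0:X(s)\notin\Omega\}>0,\qquad (\xb,\vb)=Z(\tb).
\]
The quantity $|v|^2+2gx_3$ is constant along $Z$. Thus $w$ is constant too, and $\big||V(s)|^2-|v|^2\big|\le2gH$ for $s\le\tb$. An arc of duration $s$ rises $gs^2/8$ above its chord, and $|X(\tb)-x|\le\operatorname{diam}\Omega$. Therefore
\begin{equation}\label{tb}
\tb<\tau:=3\sqrt{H/g},\qquad \tb\le C\jv^{-1}.
\end{equation}
Since $\p\Omega$ is compact and $C^1$, for all $R,\alpha>0$ there is $\delta>0$ such that
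\begin{equation}\label{cone}
\tb(x,v)>\delta\qquad\text{if }x\in\p\Omega,\quad |v|\le R,\quad n(x)\cdot v\ge\alpha .
\end{equation}
The same holds for forward flights when $n(x)\cdot v\le-\alpha$.

Let $x,y\in\p\Omega$ and $s>0$. The arc that leaves $y$ and reaches $x$ after time $s$ has initial and final velocities
\[
v'=\frac{x-y}{s}+\frac{gs}{2}e_3,\qquad v=\frac{x-y}{s}-\frac{gs}{2}e_3 .
\]
Since $\p_sv=-v'/s$ and $\p_yv=-I/s$, the map $(s,y)\mapsto v$ has Jacobian $|n(y)\cdot v'|/s^3$. By the area formula, for bounded Borel $j$,
\begin{equation}\label{cov}
\int_{n(x)\cdot v>0}\mu_w(\xb,\vb)\,j(\tb,\xb)\,(n(x)\cdot v)\dd v=\int_0^\tau\!\!\int_{\p\Omega}k(s,x,y)\,j(s,y)\dd S_y\dd s .
\end{equation}
Here
\[
k(s,x,y)=\mu_w(y,v')\,\frac{(n(x)\cdot v)\,|n(y)\cdot v'|}{s^3}
\]
if the arc lies in $\Omega$ apart from its endpoints, and $k=0$ otherwise. Put $\varpi(\delta)=\sup_x\int_0^\delta\int_{\p\Omega}k\dd S_y\dd s$. The Gaussian decay of $\mu_w$, \eqref{cone} and \eqref{cov} give
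\begin{equation}\label{k}
0\le k\le Cs^{-3},\qquad \varpi(\tau)\le C,\qquad \lim_{\delta\to0}\varpi(\delta)=0,
\end{equation}
uniformly over the walls satisfying \eqref{wall}.

\subsection{The collisionless problem}

\begin{definition}\label{def:sol}
Let $f,h$ be Borel, with $\|f(t)\|$ and $\|h(t)\|$ locally bounded. We say that $\cT f=h$ with data $f_0$ if, for all $t\ge0$ and $(x,v)\in\cD$,
\begin{equation}\label{mild}
f(t,x,v)=\one_{t<\tb}f_0(Z(t))+\one_{t\ge\tb}\,\mu_w(\xb,\vb)\,j_f(t-\tb,\xb)+\int_0^{\min\{t,\tb\}}h(t-s,Z(s))\dd s .
\end{equation}
\end{definition}

Thus the notation $\cT f=h$ always includes the boundary condition \eqref{bc}. Flights issued from $\gamma_-$ cover $\Omega\times\R^3$ up to a null set, with $\mathrm dx\dd v=|n\cdot v|\dd S\dd v\dd s$, and the same is true of flights ending on $\gamma_+$. Integrating along them gives Green's formula: if $\beta$ is $C^1$, $e=|v|^2/2+gx_3$ and the integrals converge, then, in time-integrated form,
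\begin{equation}\label{green}
\frac{\mathrm d}{\mathrm dt}\iint\beta(f,e)=\iint\p_f\beta(f,e)\,h-\int_{\p\Omega}\int_{\R^3}\beta(f,e)\,(n\cdot v)\dd v\dd S .
\end{equation}
In particular, $\frac{\mathrm d}{\mathrm dt}\iint f=\iint h$.

\begin{lemma}\label{lem:lin}
(i) The problem $\cT f=h$, $f(0)=f_0\in\cX$, has the unique solution
\[
f(t)=S(t)f_0+\int_0^tS(t-s)h(s)\dd s .
\]
The semigroup $S(t)$ preserves nonnegativity and mass, and $\|S(t)f_0\|\le Ce^{Ct}\|f_0\|$.

(ii) If $0\le\sigma(t,x)\le\bar\nu$, $\cT f+\sigma f\ge0$ and $f_0\ge0$, then $f\ge0$.

(iii) There is $\delta_1>0$ such that, if $f_0,h\ge0$, then for all $t\ge0$
\[
\int_0^\tau\!\!\int_{\p\Omega}j_f\ge\|f_0\|_1,\qquad \int_t^{t+\delta_1}\!\!\int_{\p\Omega}j_f\le C\|f(t+\delta_1)\|_1 .
\]

(iv) If $f_0$ is positive, then $\inf\{S(t)f_0(x,v):t\le t_1,\ |v|\le R\}>0$ for all $t_1$ and $R$.
\end{lemma}

\begin{proof}
(i) By \eqref{cov}, formula \eqref{mild} is equivalent to a Volterra equation $j_f=k*j_f+d$. Here
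\[
(k*j)(t,x)=\int_0^t\!\!\int_{\p\Omega}k(s,x,y)j(t-s,y)\dd S_y\dd s,
\]
and $d$ is the outgoing flux of the first and third terms of \eqref{mild}. By \eqref{k}, $\sup_x\iint e^{-Cs}k\dd S_y\dd s\le\frac12$ for $C$ large. The Neumann series therefore converges in the norm $\sup e^{-Ct}|j|$, and it preserves nonnegativity. The assertions follow.

(ii) The function $u=e^{\bar\nu t}f$ solves $\cT u=(\bar\nu-\sigma)u+h$ with $h\ge0$. Its Picard iterates are nonnegative.

(iii) Almost every flight present at time $0$ ends on $\gamma_+$ before time $\tau$. This gives the first inequality. By \eqref{cone}, flights emitted with $|v|\le1$ and $n\cdot v\le-\frac12$ last longer than some $\delta_1$. They carry a fixed fraction of the emitted flux, which gives the second inequality.

(iv) Let $J(t)$ be the infimum of the flux of $S(\cdot)f_0$ over $[0,t]\times\p\Omega$, with $J(t)=\infty$ for $t<0$. Keep only the velocities with $|v|\le1$ and $n\cdot v\ge\frac12$ in the flux. Then \eqref{cone} and \eqref{mild} give $J(t)\ge c'\min\{1,J(t-\delta)\}$, where $c'>0$ depends on $f_0$. Hence $J(t)>0$ for all $t$, and \eqref{mild} gives the claim.
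\end{proof}

\begin{lemma}\label{lem:doeblin}
If $0\le f_0\in\cX$, then
\begin{equation}\label{doeblin}
S(3\tau)f_0\ge c\,e^{-C|v|^2}\|f_0\|_1\quad\text{on }\cD .
\end{equation}
Moreover, if $f_0\in\cX$ and $\iint f_0=0$, then $\|S(t)f_0\|_1\le Ce^{-ct}\|f_0\|_1$.
\end{lemma}

The proof is given in the appendix.

\subsection{Estimates of the local Maxwellian}

We use the following inequality of Perthame and Pulvirenti \cite{PP}: for $q>5$ and $F=F(v)\ge0$, one has $\sup\jv^qM(F)\le C_q\sup\jv^qF$. In our notation,
\begin{equation}\label{pp}
\|M(F)\|\le C\|F\| .
\end{equation}

\begin{lemma}\label{lem:max}
Let $F,G$ be functions of $v$ with $F,G\ge\kappa\one_{|v|\le1}$, where $\kappa>0$.

(i) We have $\rho T\ge c\kappa$, and hence $M(F)\le C\kappa^{-3/2}\rho^{5/2}$.

(ii) If also $F,G\le K\jv^{-q}$, then $\nu_F:=\nu(\rho,T)\ge\nu_0>0$ and
\[
|\nu_F-\nu_G|\le C'|a(F-G)|,\qquad |M(F)-M(G)|\le C'|a(F-G)|\,e^{-|v|^2/C'} .
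\]
The constants $\nu_0,C'$ depend only on $\kappa,K,q$ and the function $\nu$.
\end{lemma}

\begin{proof}
For (i), note that $3\rho T\ge\kappa\int_{|v|\le1}|v-U|^2\dd v\ge\kappa\int_{|v|\le1}|v|^2\dd v$. The bounds in (ii) define a convex set of functions. On this set, $(\rho,U,T)$ stays in a compact subset of $(0,\infty)\times\R^3\times(0,\infty)$, where it is a smooth function of $a(F)$. Apply the mean value theorem along the segment from $F$ to $G$.
\end{proof}

The next lemma is the estimate for cold collisions. It is important that $C_0$ does not depend on the weight.

\begin{lemma}\label{lem:cold}
Let $W:\R^3\to(0,\infty)$ be such that $\log W$ is $L$-Lipschitz. If $F\ge0$ has temperature $0<T\le L^{-2}$, then
\[
\sup_vW\,M(F)\le C_0\sup_vW\,F ,
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $N=\sup WF$. By Chebyshev's inequality, the ball $|v-U|\le\sqrt{6T}$ contains at least half of the mass of $F$. On this ball $F\le e^{\sqrt6}N/W(U)$. Hence $\rho T^{-3/2}\le CN/W(U)$ with an absolute constant. Finally,
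\[
W(v)\,e^{-\frac{|v-U|^2}{2T}}\le W(U)\,e^{L|v-U|-\frac{|v-U|^2}{2T}}\le W(U)\,e^{L^2T/2}\le e^{1/2}\,W(U).\qedhere
\]
\end{proof}

\subsection{Well-posedness}

\begin{lemma}\label{lem:wp}
Every solution conserves mass and satisfies
\begin{equation}\label{crude}
\|F(t)\|\le Ce^{Ct}\|F_0\|,\qquad F(t)\ge e^{-\bar\nu t}S(t)F_0 .
\end{equation}
For positive $F_0\in\cX$ there is a unique global solution. For each $t$, the map $\Phi_t$ is Lipschitz on any bounded set of data with a common positive lower bound.
\end{lemma}

\begin{proof}
Mass is conserved by \eqref{green}. We have $\cT F\le\bar\nu M(F)$ and $\cT F+\bar\nu F\ge0$. Lemma \ref{lem:lin}, \eqref{pp} and Gronwall's inequality then give \eqref{crude}.

For existence, let $F^0(t)=e^{-\bar\nu t}S(t)F_0$, and solve
\[
\cT F^{\ell+1}+\bar\nu F^{\ell+1}=\nu_{F^\ell}M(F^\ell)+(\bar\nu-\nu_{F^\ell})F^\ell,\qquad F^{\ell+1}(0)=F_0 .
\]
By induction, $F^\ell\ge F^0$ and $\|F^\ell(t)\|\le Ce^{Ct}\|F_0\|$, with a larger $C$ independent of $\ell$. By Lemma \ref{lem:lin}(iv), Lemma \ref{lem:max}(ii) applies to all the iterates on any interval $[0,t_1]$. The right-hand side is thus Lipschitz in $\cX$ along the iterates. It follows that $\|F^{\ell+1}(t)-F^\ell(t)\|\le C'(C't)^\ell/\ell!$ on $[0,t_1]$, and the sequence converges to a solution.

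By \eqref{crude}, the same Lipschitz estimate applies to any two solutions with positive data. This gives uniqueness and the last assertion.
\end{proof}

\section{Uniform $L^\infty$ estimate by the method of characteristics}\label{sec:linf}

Theorem \ref{thm:bound} follows from the next proposition, in which the time $8\tau$ does not depend on $\e$.

\begin{proposition}\label{prop:key}
For every $\e>0$ there is $C_\e$ such that every solution of mass $m$ satisfies
\[
\|F(8\tau)\|\le\e\|F_0\|+C_\e m .
\]
\end{proposition}

We first estimate velocity averages when the source is large only on a small set.

\begin{lemma}\label{lem:avg}
For every $\e>0$ there are $\theta\in(0,1)$ and $C_\e$ with the following property. Let $\cT f=h$ on $[0,5\tau]$ with $f_0,h\ge0$. Suppose that
\[
\|f_0\|\le K,\qquad\|h(t)\|\le K,\qquad \|f_0\|_1+\int_0^{5\tau}\|h(t)\|_1\dd t\le B,\qquad h\le B+K\one_E(t,x),
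\]
where $E$ is a Borel set whose sections $E_t\subset\Omega$ have measure at most $\theta$. Then, for $2\tau\le t\le5\tau$,
\[
\sup_{\p\Omega}j_f(t)+\sup_\Omega\int_{\R^3}\jv^2f(t)\dd v\le\e K+C_\e B .
\]
\end{lemma}

\begin{proof}
Extend $h$ by zero for $t>5\tau$. By Lemma \ref{lem:lin},
\begin{equation}\label{flux}
j_f\le CK\ \text{ on }[0,5\tau],\qquad \int_0^{5\tau}\!\!\int_{\p\Omega}j_f\le CB .
\end{equation}
For $\tau\le t\le5\tau$ and $x\in\overline\Omega$, set
\[
I(t,x)=\int_{\{v:\,(x,v)\in\cD\}}\jv^2\int_0^{\tb}h(t-s,Z(s))\dd s\dd v .
\]
Let $R\ge1$ and $0<\delta<\tau$. Since $h(t-s,Z(s))\le K\jv^{-q}$, the region $|v|>R$ contributes at most $CKR^{5-q}$, and the region $s<\delta$ at most $CK\delta$. In the remaining region we use $h\le B+K\one_E$. The map $v\mapsto X(s)$ is affine with Jacobian $s^3$, so
\[
|\{v:X(s)\in E_{t-s}\}|\le\theta s^{-3}.
\]
Therefore
\begin{equation}\label{I}
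I(t,x)\le CK\big(R^{5-q}+\delta+R^2\delta^{-2}\theta\big)+CR^5B .
\end{equation}

For $t\ge\tau$ the initial term in \eqref{mild} is absent. We split $k*j_f$ at $s=\delta$ and use \eqref{k} and \eqref{flux}. This gives
\[
j_f(t,x)\le CK\varpi(\delta)+C\delta^{-3}B+I(t,x),\qquad x\in\p\Omega .
\]
For $t\ge2\tau$ and $x\in\Omega$, formula \eqref{mild} also gives
\[
\int_{\R^3}\jv^2f(t,x,v)\dd v\le C\sup_{[t-\tau,t]\times\p\Omega}j_f+I(t,x).
\]
We conclude from \eqref{I} by choosing $R$ large, then $\delta$ small, and finally $\theta$ small.
\end{proof}

Next we construct a bounded escape function. Its existence reflects the fact that no trajectory, not even one starting at rest, stays in $\Omega$.

\begin{lemma}\label{lem:escape}
On $\overline\Omega\times\R^3$, the function
\[
\phi(x,v)=\frac{3(x_3-2H)\,v_3}{v_3^2+2gx_3+gH}
\]
satisfies $|\phi|\le\tau$, $|\nabla_v\phi|\le6/g$ and $\cT\phi\ge1$.
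\end{lemma}

\begin{proof}
Put $b=2gx_3+gH\in[gH,3gH]$. Then $|\phi|\le6H/(2\sqrt b)\le\tau$ and $|\p_{v_3}\phi|\le6H/b\le6/g$. The denominator is annihilated by $\cT$, so
\[
\cT\phi=\frac{3\big(v_3^2+g(2H-x_3)\big)}{v_3^2+b}\ge\frac{3(v_3^2+gH)}{v_3^2+3gH}\ge1.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:key}}]
Write $M=M(F)$. By \eqref{crude} and \eqref{pp}, there is $K=C\|F_0\|$ that bounds $\|F(t)\|$ and $\bar\nu\|M(t)\|$ on $[0,8\tau]$.

\textbf{Step 1: large Maxwellians occupy a small volume.}
Apply \eqref{crude} from time $t-3\tau$, and then \eqref{doeblin}. We obtain
\begin{equation}\label{lower}
F(t,x,v)\ge c\,m\,e^{-C|v|^2}\qquad\text{for }t\ge3\tau .
\end{equation}
By Lemma \ref{lem:max}(i), $M\le Cm^{-3/2}\rho^{5/2}$ for $t\ge3\tau$. Given $\theta\in(0,1)$, let $E=\{\rho>m/\theta\}$. By conservation of mass, its time sections have measure at most $\theta$. Moreover,
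\[
\bar\nu M\le C\theta^{-5/2}m+K\one_E\qquad\text{on }[3\tau,8\tau].
\]

\textbf{Step 2: the density and the wall flux.}
On $[3\tau,8\tau]$, the solution of $\cT f=\bar\nu M$ with $f(3\tau)=F(3\tau)$ dominates $F$. Since $\|F(t)\|_1=\|M(t)\|_1=m$, Lemma \ref{lem:avg} applies with $B=C\theta^{-5/2}m$. Hence, for every $\e'>0$,
\begin{equation}\label{J}
J:=\sup_{[5\tau,8\tau]\times\p\Omega}j_F+\sup_{[5\tau,8\tau]\times\Omega}\rho\ \le\ \e'K+C_{\e'}m .
\end{equation}

\textbf{Step 3: the weighted estimate.}
For $\Lambda\ge1$ and $5\tau\le t\le8\tau$, define
\[
W(t,x,v)=w(x,v)\,e^{\Lambda(t-6\tau-\phi(x,v))},\qquad N(t)=\sup_{\cD}W(t)F(t).
\]
By Lemma \ref{lem:escape},
\begin{equation}\label{W}
W(5\tau)\le w,\qquad W(8\tau)\ge e^{\Lambda\tau}w,\qquad W\le e^{3\Lambda\tau}w,\qquad W(t,x,v)\le W(t-s,Z(s)),
\end{equation}
the last inequality holding for $0\le s\le\min\{t-5\tau,\tb\}$. In addition, $\log W$ is Lipschitz in $v$ with constant $L=q+6\Lambda/g$.

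We write \eqref{mild} with initial time $5\tau$ and discard the loss term:
\[
F(t,x,v)\le\one_{t-5\tau<\tb}F(5\tau,Z(t-5\tau))+\one_{t-5\tau\ge\tb}\,\mu_w(\xb,\vb)j_F(t-\tb,\xb)
+\bar\nu\int_0^{\min\{t-5\tau,\tb\}}M(t-s,Z(s))\dd s .
\]
Multiply by $W(t,x,v)$ and use \eqref{W}. The first term is at most $K$, and the second is at most $Ce^{3\Lambda\tau}J$. For the collision term, let $R\ge1$ and distinguish three cases.

\emph{Fast particles.} If $|v|>R$, then by \eqref{tb} the whole term is at most
\[
e^{3\Lambda\tau}K\tb\le Ce^{3\Lambda\tau}K/R .
\]

\emph{Warm collisions.} Let $|v|\le R$, and consider the times $s$ with $T(t-s,X(s))>L^{-2}$. There $M\le L^3\rho\le L^3J$, while $W\le Ce^{3\Lambda\tau}R^q$. These times contribute at most $Ce^{3\Lambda\tau}R^qL^3J$.

\emph{Cold collisions.} At the remaining times, \eqref{W} and Lemma \ref{lem:cold} give
\[
W(t,x,v)\,M(t-s,Z(s))\le(WM)(t-s,Z(s))\le C_0N(t-s).
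\]

Altogether,
\[
N(t)\le K+Ce^{3\Lambda\tau}\big(R^{-1}K+R^qL^3J\big)+C_0\bar\nu\int_{5\tau}^tN(s)\dd s .
\]
The Gronwall factor $e^{3C_0\bar\nu\tau}$ does not depend on $\Lambda$. Since $\|F(8\tau)\|\le e^{-\Lambda\tau}N(8\tau)$, we arrive at
\[
\|F(8\tau)\|\le C\big(e^{-\Lambda\tau}+e^{2\Lambda\tau}R^{-1}\big)K+Ce^{2\Lambda\tau}R^qL^3J .
\]
Choose $\Lambda$ large, then $R$ large, and then $\e'$ small in \eqref{J}. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}

Existence and uniqueness are contained in Lemma \ref{lem:wp}. Iterating Proposition \ref{prop:key} with $\e=e^{-8\tau}$ gives
\[
\|F(8\ell\tau)\|\le e^{-8\ell\tau}\|F_0\|+Cm,\qquad \ell=0,1,2,\dots
\]
Together with \eqref{crude} on each interval of length $8\tau$, this proves \eqref{main}.

The lower bound in \eqref{gauss} is \eqref{lower}. For $t\ge3\tau+\log^+(\|F_0\|/m)$ we have both \eqref{lower} and $\|F(t)\|\le Cm$. Hence
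\[
c\le\rho/m\le C,\qquad c\le T\le C,\qquad |U|\le C,\qquad j_F\le Cm,
\]
and so $M(F)\le Cme^{-c|v|^2}$. After a further time $\tau$, formula \eqref{mild} gives the upper bound in \eqref{gauss}. \qed

\section{Stability estimate and the attractor}\label{sec:stab}

From now on $m$ is fixed, and constants may also depend on $m$ and on the function $\nu$. Let $\cK\subset\cX$ be the closed set of functions of mass $m$ that satisfy the bounds \eqref{gauss}, and put
\[
\cB=\{F_0\in\cK:\ \Phi_tF_0\in\cK\text{ for all }t\ge0\}.
\]
Then $\Phi_t\cB\subset\cB$, and $\cB$ is closed by Lemma \ref{lem:wp}. By Theorem \ref{thm:bound}, every solution of mass $m$ lies in $\cB$ for $t\ge t_0$.

\begin{proposition}\label{prop:squeeze}
There are $t_1>0$ and a finite partition of $(0,t_1)\times\Omega$ into products $Q=I_l\times\Omega_i$ such that the map
\[
\Pi F_0=\Big(\int_Qa(\Phi_tF_0)\dd x\dd t\Big)_Q
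\]
is Lipschitz on $\cB$ and satisfies
\begin{equation}\label{squeeze}
\|\Phi_{t_1}F_0-\Phi_{t_1}G_0\|\le\tfrac14\|F_0-G_0\|+C\,|\Pi F_0-\Pi G_0|,\qquad F_0,G_0\in\cB .
\end{equation}
\end{proposition}

The difference $f=F-G$ of two solutions in $\cB$ satisfies
\[
\cT f+\nu_Ff=\nu_F\big(M(F)-M(G)\big)+(\nu_F-\nu_G)\big(M(G)-G\big).
\]
By Lemma \ref{lem:max}(ii) and \eqref{gauss}, this equation has the form
\begin{equation}\label{diff}
\cT f+\sigma f=r,\qquad 0<\nu_0\le\sigma(t,x)\le\bar\nu,\qquad |r|\le C_1|a(f)|\,e^{-|v|^2/C_1}.
\end{equation}

\begin{lemma}\label{lem:stab}
Every solution of \eqref{diff} satisfies, with constants depending also on $C_1$,
\begin{align}
\|f(t)\|&\le Ce^{Ct}\|f(0)\|,\label{s1}\\
\|f(t)\|_1&\le e^{-\nu_0t}\|f(0)\|_1+C\int_0^t\|a(f)(s)\|_{L^1(\Omega)}\dd s,\label{s2}\\
\|f(5\tau)\|&\le\tfrac12\|f(0)\|+C\sup_{0\le s\le5\tau}\|f(s)\|_1 .\label{s3}
\end{align}
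\end{lemma}

\begin{proof}
Let $\sigma_0\in\{0,\nu_0\}$, and let $\bar f\ge0$ solve $\cT\bar f+\sigma_0\bar f=|r|$ with $\bar f(0)=|f(0)|$. Lemma \ref{lem:lin}(ii), applied to $\bar f\pm f$, gives $|f|\le\bar f$. The choice $\sigma_0=0$ and Gronwall's inequality give \eqref{s1}. The choice $\sigma_0=\nu_0$ and the mass balance give \eqref{s2}.

For \eqref{s3}, take $\sigma_0=0$ and $K=C\|f(0)\|$, and set
\[
b=\sup_{s\le5\tau}\|\jv^2f(s)\|_1,\qquad E=\Big\{(t,x):\int_{\R^3}\jv^2|f|\dd v>b/\theta\Big\}.
\]
The sections of $E$ have measure at most $\theta$, and $|r|\le Cb/\theta$ outside $E$. Lemma \ref{lem:avg} applies to $\bar f$ with $B=Cb/\theta$. It bounds $j_{\bar f}$ and $|a(f)|$ by $C\e K+C_\e b$ on $[4\tau,5\tau]$. Formula \eqref{mild} for $\bar f$ at time $5\tau$ then gives
\[
\|f(5\tau)\|\le C\e K+C_\e b .
\]
Finally, $b\le CR^{5-q}K+CR^2\sup_{s\le5\tau}\|f(s)\|_1$ for $R\ge1$. Choose $\e$ small and then $R$ large.
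\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:squeeze}}]
Let $f=F-G$ and $y_\ell=\|f(5\ell\tau)\|$. By \eqref{s2} and \eqref{s3},
\[
y_{\ell+1}\le\tfrac12y_\ell+Ce^{-5\nu_0\ell\tau}y_0+C\int_0^{5(\ell+1)\tau}\|a(f)\|_{L^1(\Omega)}\dd s .
\]
Iterating, we find a multiple $t_1$ of $5\tau$ such that
\begin{equation}\label{quasi}
\|f(t_1)\|\le\tfrac18\|f(0)\|+C_2\|a(f)\|_{L^1((0,t_1)\times\Omega)} .
\end{equation}

We claim that the functions $a(f)/\|f(0)\|$, for distinct $F_0,G_0\in\cB$, form a relatively compact subset of $L^1((0,t_1)\times\Omega)$. We use the averaging lemma of \cite{GLPS}: if $u$ and $(\p_t+v\cdot\nabla_x)u$ are bounded in $L^2(\R\times\R^3\times\R^3)$, and $\chi(v)$ is bounded with compact support, then $\int u\chi\dd v$ is bounded in $H^{1/2}(\R\times\R^3)$.

Normalize $f$ so that $\|f(0)\|=1$. By \eqref{diff} and \eqref{s1}, $|f|+|\cT f|\le C\jv^{-q}$ on $(0,t_1)$. For $\zeta\in C_c^\infty((0,t_1)\times\Omega)$, pass to the freely falling frame by setting
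\[
u(t,x,v)=(\zeta f)\big(t,\ x-\tfrac g2t^2e_3,\ v-gte_3\big).
\]
Then $u$ and $(\p_t+v\cdot\nabla_x)u$ are bounded in $L^2$. Since $q>5$, large velocities contribute uniformly little to $a(u)$, so $a(u)$ is relatively compact in $L^1$. The vector $\zeta a(f)$ is obtained from $a(u)$ by a translation in $x$ and a matrix, both depending smoothly on $t$. Since $a(f)$ is uniformly bounded and $\zeta$ is arbitrary, the claim follows.

On a compact subset of $L^1$, the averages over a partition converge uniformly to the function as the mesh tends to zero. Hence, for a sufficiently fine product partition,
\[
\|a(f)\|_{L^1((0,t_1)\times\Omega)}\le\frac{\|f(0)\|}{8C_2}+\sum_Q\Big|\int_Qa(f)\dd x\dd t\Big| .
\]
With \eqref{quasi}, this proves \eqref{squeeze}. The map $\Pi$ is Lipschitz by \eqref{s1}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:attr}}

Let $D\subset\cB$ have diameter at most $d$. Then $\Pi D$ is a subset of a fixed Euclidean space, with diameter at most $C'd$. It can be covered by $N_1$ sets of diameter at most $d/(4C)$, where $C$ is the constant in \eqref{squeeze} and $N_1$ depends on neither $D$ nor $d$. By \eqref{squeeze}, $\Phi_{t_1}D$ is then a union of $N_1$ subsets of $\cB$ of diameter at most $d/2$. By induction,
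\begin{equation}\label{cover}
\Phi_{\ell t_1}\cB\ \text{ is covered by }N_1^\ell\text{ sets of diameter at most }2^{-\ell}\operatorname{diam}\cB .
\end{equation}

The sets $\Phi_t\cB$ decrease in $t$. Define
\[
\cA=\bigcap_{t\ge0}\overline{\Phi_t\cB}\subset\cB .
\]
By \eqref{cover}, $\cA$ is compact and has upper box-counting dimension at most $\log_2N_1$. This is (2).

If $s_k\to\infty$ and $F_k\in\cB$, then \eqref{cover} shows that the sequence $\Phi_{s_k}F_k$ is totally bounded. Its limit points belong to $\cA$. Hence $\cA$ is nonempty and attracts $\cB$ uniformly. By Theorem \ref{thm:bound}, it attracts all solutions of mass $m$, uniformly for bounded data. The continuity of $\Phi_t$ on $\cB$ gives $\Phi_t\cA\subset\cA$. Conversely, if $G=\lim\Phi_{s_k}F_k\in\cA$, then $G=\Phi_tG'$, where $G'\in\cA$ is a limit point of $\Phi_{s_k-t}F_k$. This proves (1).

For (3), take the sets $\Omega_i$ of Proposition \ref{prop:squeeze}. Both solutions eventually lie in $\cB$, and the hypothesis implies $\Pi F(t)-\Pi G(t)\to0$. By \eqref{squeeze}, the finite number $y=\limsup_{t\to\infty}\|F(t)-G(t)\|$ satisfies $y\le y/4$. Hence $y=0$. \qed

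\section{Dissipation estimate for nearly isothermal walls}\label{sec:diss}

In this section $\delta_w\le\frac12$ and $A=2$, so the set $\cK$ and the preceding constants are the same for all the walls considered. For $\delta_w=0$, the function $\mu_g$ is a steady solution, and so it belongs to $\cK$.

For each $x$, let $\mathbf P$ be the orthogonal projection in $L^2(\mu_g^{-1}\dd v)$ onto $\operatorname{span}\{1,v,|v|^2\}\mu_g$. This is the derivative of $M$ at $\mu_g$. The linearized collision operator is
\[
\cL=\nu_g(\mathbf I-\mathbf P),\qquad \nu_g(x)=\nu\Big(\int\mu_g\dd v,\,1\Big).
\]

\begin{proposition}\label{prop:decay}
Let $\delta_w=0$, and let $f$ be one of the following:
\begin{enumerate}
\item[(a)] $f=F-\mu_g$, where $F$ is a solution in $\cB$;
\item[(b)] a solution of $\cT f+\cL f=0$ with $f(0)\in\cX$ and $\iint f(0)=0$.
\end{enumerate}
Then $\|f(t)\|\le Ce^{-ct}\|f(0)\|$.
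\end{proposition}

In both cases $f$ has zero mass and satisfies \eqref{diff}. In case (a), $\sigma=\nu_F$ and $r=\nu_F(M(F)-\mu_g)$. In case (b), $\sigma=\nu_g$ and $r=\nu_g\mathbf Pf$. In both cases $h:=\cT f$ satisfies $\int h\dd v=0$.

\begin{lemma}\label{lem:diss}
In both cases, $\int_0^\infty\|h(s)\|_1^2\dd s\le C\|f(0)\|^2$.
\end{lemma}

\begin{proof}
By \eqref{s1}, it suffices to estimate the integral over $(\tau,\infty)$. Integrating \eqref{diff} over one flight gives
\begin{equation}\label{tail}
|f(t,x,v)|\le\mu_w(\xb,\vb)\,|j_f(t-\tb,\xb)|+\int_0^{\tb}|r(t-s,Z(s))|\dd s,\qquad t\ge\tau .
\end{equation}
We also use the Darroz\`es--Guiraud inequality. Since $\delta_w=0$, the value of $f/\mu_g$ on $\gamma_-$ is the mean of its values on $\gamma_+$ with respect to the probability measure $\mu_w\,(n\cdot v)\dd v$. The same is true of $F/\mu_g$. By Jensen's inequality, the boundary term in \eqref{green} is therefore nonpositive for the functionals $\iint f^2/\mu_g$ and $\mathcal H(F)=\iint F\log(F/\mu_g)$.

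In case (b), \eqref{tail} and \eqref{s1} give
\begin{equation}\label{third}
|f(t)|\le C\|f(t-\tau)\|\,e^{-|v|^2/3}.
\end{equation}
Thus $f^2/\mu_g$ has Gaussian decay for $t\ge\tau$. By the Cauchy--Schwarz inequality and \eqref{green},
\[
\int_\tau^\infty\|h\|_1^2\dd s\le C\int_\tau^\infty\!\!\iint\nu_g\frac{|(\mathbf I-\mathbf P)f|^2}{\mu_g}\dd s\le C\iint\frac{f(\tau)^2}{\mu_g}\le C\|f(0)\|^2 .
\]

In case (a), the bounds \eqref{gauss} justify \eqref{green} for $\mathcal H$. The function $\log(M(F)/\mu_g)$ is a collision invariant, and $\mathcal H\ge0$. Pinsker's inequality therefore gives
\[
\int_\tau^\infty\|h\|_1^2\dd s\le C\int_\tau^\infty\!\!\iint\nu_F\,(F-M(F))\log\frac F{M(F)}\dd s\le C\,\mathcal H(F(\tau)).
\]
It remains to show that $\mathcal H(F(\tau))\le C\|f(0)\|^2$. Suppose first that $\|f(0)\|\le\e_0$, with $\e_0$ small. By \eqref{s1}, on $[0,\tau]$ every function on the segment from $\mu_g$ to $F$ has temperature at most $6/5$. The mean value theorem gives $|r|\le C\|f(0)\|e^{-|v|^2/3}$ on this interval. So \eqref{third} holds at $t=\tau$, and
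\[
\mathcal H(F(\tau))\le\iint\frac{f(\tau)^2}{\mu_g}\le C\|f(0)\|^2 .
\]
If $\|f(0)\|>\e_0$, the same bound holds because $\mathcal H$ is bounded on $\cK$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:decay}}]
By Duhamel's formula and Lemma \ref{lem:doeblin}, $\|f(t)\|_1\le Cu(t)$, where
\[
u(t)=e^{-ct}\|f(0)\|+\int_0^te^{-c(t-s)}\|h(s)\|_1\dd s .
\]
Lemma \ref{lem:diss} and Young's inequality give $\|u\|_{L^2(0,\infty)}\le C\|f(0)\|$. Moreover, $u(s)\le e^{c(t-s)}u(t)$ for $s\le t$. With $y_\ell=\|f(5\ell\tau)\|$, estimate \eqref{s3} therefore gives
\[
y_{\ell+1}\le\tfrac12y_\ell+C\|u\|_{L^2(5(\ell+1)\tau,\,5(\ell+2)\tau)} .
\]
It follows that $\sum_{\ell\ge0}y_\ell^2\le Cy_0^2$.

We finish with Datko's argument \cite{Da}. By time translation, the sums $s_\ell=\sum_{k\ge\ell}y_k^2$ satisfy
\[
s_\ell\le Cy_\ell^2=C(s_\ell-s_{\ell+1}).
\]
Hence $s_\ell$ decays geometrically, and \eqref{s1} covers the intermediate times.
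\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}

Let $S^0$, $\Phi^0$ and $\mu_w^0$ correspond to the wall with $T_w=1$ and $U_w=0$. We have $|\mu_w-\mu_w^0|\le C\delta_we^{-c|v|^2}$. Subtracting the two versions of \eqref{mild} and solving the Volterra equation as in Lemma \ref{lem:lin}, we obtain
\begin{equation}\label{SS}
\|S(t)f-S^0(t)f\|\le Ce^{Ct}\delta_w\|f\| .
\end{equation}

\textbf{Step 1: all solutions approach $\mu_g$.}
Let $\e>0$. By Theorem \ref{thm:bound} and Proposition \ref{prop:decay}(a), there is $t_\e$ such that $\|\Phi^0_{t_\e}F_0-\mu_g\|\le\e/2$ for all $F_0\in\cK$. Duhamel's formula, \eqref{SS} and the Lipschitz estimate in the proof of Lemma \ref{lem:wp} give
\[
\|\Phi_{t_\e}F_0-\Phi^0_{t_\e}F_0\|\le C_\e\delta_w,\qquad F_0\in\cK .
\]
Suppose that $C_\e\delta_w\le\e/2$, and let $F$ be a solution in $\cB$. Applying these bounds to $F(t-t_\e)$, we get
\begin{equation}\label{near}
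\|F(t)-\mu_g\|\le\e\qquad\text{for all }t\ge t_\e .
\end{equation}

\textbf{Step 2: contraction.}
By Proposition \ref{prop:decay}(b), there is $t_2$, independent of $\e$, such that the linearized flow with the isothermal wall reduces the norm of zero-mass data by a factor $4$ in time $t_2$.

Let $F,G$ be solutions in $\cB$, let $f=F-G$, and let $t\ge t_\e$. By \eqref{near}, Lemma \ref{lem:max}(ii) and Taylor's formula, after time $t$ we have
\[
|\nu_F-\nu_g|+\|M(G)-G\|\le C\e,\qquad \|M(F)-M(G)-\mathbf Pf\|\le C\e\|f\|,
\]
where the norms are taken over $\Omega\times\R^3$. Consequently $\|\cT f+\cL f\|\le C\e\|f\|$. We compare $f$ on $[t,t+t_2]$ with the linearized solution that starts from $f(t)$. Using \eqref{s1}, \eqref{SS} and Gronwall's inequality, we find
\[
\|f(t+t_2)\|\le\big(\tfrac14+C(\e+\delta_w)\big)\|f(t)\|,
\]
with $C$ independent of $\e$. Fix $\e$ and then $\delta_0$ so that \eqref{near} holds and this factor is at most $\frac12$. Then, for some $\lambda\in(0,1]$,
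\begin{equation}\label{contr}
\|\Phi_tF_0-\Phi_tG_0\|\le Ce^{-\lambda t}\|F_0-G_0\|,\qquad F_0,G_0\in\cB .
\end{equation}

\textbf{Step 3: conclusion.}
Since $\Phi_t\cA=\cA$, estimate \eqref{contr} shows that $\cA$ has diameter zero. Its only element $F_s$ is therefore a steady solution.

Let $F$ be any solution of mass $m$, and note that $m\le C\|F_0\|$. For $t\ge t_0$, estimate \eqref{contr} gives
\[
\|F(t)-F_s\|\le Ce^{-\lambda(t-t_0)}\le Ce^{-\lambda t}\|F_0\|,
\]
because $e^{t_0}\le C\|F_0\|/m$ and $\lambda\le1$. For $t\le t_0$ we have $m\le Ce^{-t}\|F_0\|$, and the same bound follows from \eqref{main}. Applying this estimate to another steady solution proves uniqueness. In particular, $F_s=\mu_g$ when $\delta_w=0$. \qed

\appendix
\section{Proof of Lemma \ref{lem:doeblin}}

\textbf{Step 1: any two boundary points are joined by a chain of chords.}
For $x,y\in\p\Omega$, write $x\sim y$ if $x\ne y$, the open segment between them lies in $\Omega$, and this segment is transversal to $\p\Omega$ at both ends. This relation is symmetric and open. Every $x$ has a partner. Indeed, the Jacobian computation leading to \eqref{cov}, with $g=0$, shows that almost every inward ray from $x$ first meets $\p\Omega$ transversally. Hence the classes of the equivalence relation generated by $\sim$ are open, and therefore also closed.

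Suppose that there is more than one class. Let $\Gamma_1$ be one of them, and put $\Gamma_2=\p\Omega\setminus\Gamma_1$. Since $\Omega$ is connected, some $z\in\Omega$ satisfies
\[
\operatorname{dist}(z,\Gamma_1)=\operatorname{dist}(z,\Gamma_2)=:d .
\]
The open ball $B(z,d)$ lies in $\Omega$ and is tangent to $\p\Omega$ at points $x\in\Gamma_1$ and $y\in\Gamma_2$. The chord of this ball from $x$ to $y$ shows that $x\sim y$, a contradiction. So there is only one class.

\textbf{Step 2: an iterated kernel is bounded below.}
Let $O$ be the open set of $(s,x,y)$, $s>0$, for which the arc from $y$ to $x$ of duration $s$ lies in $\Omega$ apart from its endpoints and is transversal at both of them. By \eqref{wall},
\[
k\ge\underline k:=c\,\one_O\,e^{-C|v'|^2}\,\frac{(n(x)\cdot v)\,|n(y)\cdot v'|}{s^3}.
\]
The function $\underline k$ is lower semicontinuous and positive on $O$. Its iterated kernels $\underline k^{*N}$ are lower semicontinuous by Fatou's lemma.

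The arc can be parametrized as
\[
y+\xi(x-y)+\tfrac g2s^2\xi(1-\xi)e_3,\qquad 0\le\xi\le1,
\]
so it converges in $C^1$ to the segment as $s\to0$. Thus $x\sim y$ implies $(s,x,y)\in O$ for all small $s$.

Now let $s>0$ and $x,y\in\p\Omega$ be arbitrary. By Step 1 there is a chain $y=y_0\sim y_1\sim\dots\sim y_N=x$. By going back and forth along one link, we can make $N$ so large that $(s/N,y_i,y_{i-1})\in O$ for every $i$. The integrand defining $\underline k^{*N}(s,x,y)$ is then positive on a nonempty open set, so $\underline k^{*N}(s,x,y)>0$. By compactness and lower semicontinuity, there is $N_0$ such that
\[
\sum_{N=1}^{N_0}\underline k^{*N}\ge c\qquad\text{on }[\tau,2\tau]\times\p\Omega\times\p\Omega .
\]

\textbf{Step 3: conclusion.}
Let $f_0\ge0$, and let $j$ be the flux of $S(t)f_0$. Then $j\ge\underline k*j$, and hence $j\ge\underline k^{*N}*j$ for every $N$. Apply Lemma \ref{lem:lin}(iii) from time $t-2\tau$ and use the conservation of mass. For $t\ge2\tau$ we obtain
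\[
N_0\,j(t,x)\ge c\int_{t-2\tau}^{t-\tau}\!\!\int_{\p\Omega}j\ge c\|f_0\|_1 .
\]
Since $\tb<\tau$, formula \eqref{mild} at time $3\tau$ gives \eqref{doeblin}.

If $\iint f_0=0$, then $f_0^+$ and $f_0^-$ have the same mass. By \eqref{doeblin}, their images under $S(3\tau)$ have the common lower bound $\frac c2e^{-C|v|^2}\|f_0\|_1$. Subtracting it from both gives $\|S(3\tau)f_0\|_1\le(1-c')\|f_0\|_1$ with $c'>0$. Since $S(t)$ does not increase the $L^1$ norm, iteration gives the exponential decay. \qed

\end{document}
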